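\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\ga}{\mathfrak a}
\newcommand{\mm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{Configuration Varieties\\ and Approximate Multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}

{\small\noindent
Let a product of general linear groups act on a rational projective variety. The multiplicities in its coordinate ring have a limiting density on the moment polytope. Given a parametrization which, together with its inverse, has polynomial degree, we compute this density to relative error $\eps$ at any point of distance $\delta$ from the boundary. The algorithm is randomized, and its time is polynomial in the size of the parametrization, the rank, $1/\eps$ and $1/\delta$.

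For configuration varieties, this gives the asymptotic dimension and decomposition of the Schur module of an arbitrary subset family. For the space of three-factor tensors, it gives a polynomial-time relative approximation of the Kronecker coefficients themselves, for any number of rows, when the triple is interior and has a polynomially large number of boxes.

No polyhedral model is used. We turn a multiplicity into the degree of an induced variety, and estimate that degree by moving a linear section along a Brownian path.}

\vspace{1em}
\noindent{\large\bf Introduction}
\\[1em]
A family $D$ of subsets of $\{1,\ldots,n\}$, with multiplicities $\mm$, determines a Schur module $S_{D,\mm}$ for $GL(n)$. Its dual is a graded piece of the coordinate ring of a configuration variety $\FF_D$, an orbit closure in a product of Grassmannians. When $D$ is strongly separated, Magyar \cite{M} used Bott-Samelson varieties to compute the character. The exact theory in that range has since gone far: the Schubert modules treated in \cite{M} underlie Lam's rule for multiplying Schubert polynomials \cite{Lam} (see also \cite{HY}). For a general family, these methods give neither the dimension of $S_{D,\mm}$ nor its irreducible constituents.

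This is one case of a basic problem: to find the multiplicities in the coordinate ring of a projective $G$-variety. The best-known case is $\PP(\CC^n\otimes\CC^n\otimes\CC^n)$, where they are the Kronecker coefficients. For fixed $n$, these coefficients and their limiting density can be computed exactly \cite{CDW}, \cite{CDKW}. For variable $n$, deciding whether a coefficient is positive is NP-hard \cite{IMW}, so a relative approximation needs some hypothesis on the input unless NP $=$ RP. Membership in the moment polytope can be tested to accuracy $\delta$ in time polynomial in $n$ and $1/\delta$ \cite{BFG}, and quantum algorithms give additive estimates of normalized coefficients \cite{BCG}.

The closest predecessor of this paper is Narayanan's approximation of Littlewood-Richardson coefficients deep inside the Horn cone \cite{N}. He samples from the hive polytope by methods descending from Dyer, Frieze and Kannan \cite{DFK}. By Okounkov \cite{O}, the limiting density is always the volume of a convex body. For Kronecker coefficients and general Schur modules, however, we know of no efficient description of that body. Our algorithm does not need one.

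We first state the results. Theorem \ref{main} approximates the limiting density for any explicitly rational $G$-variety, and every configuration variety is of this kind. Theorem \ref{kron} approximates individual Kronecker coefficients. The errors are relative, and the point in question may lie where the density is exponentially small.

Secondly, we induce the variety from $GL(n)$ to $GL(n+a)$. The degree of the induced variety is an average of the density over a window which shrinks like $a^{-1/2}$.

Thirdly, we estimate degrees. The main step is to sample a point of a variety by following one point of a moving linear section. The motion mixes rapidly by Yau's theorem, and it can be followed efficiently because there are few branch points per sheet.

Fourthly, we show that a Kronecker coefficient is close to its asymptotic value as soon as the number of boxes is polynomially large.

Two limitations should be stated. For Schur modules we obtain the leading asymptotics under stretching, and no exact character formula. Also, the running time is polynomial in $1/\delta$ and not in $\log(1/\delta)$, so we do not reach multiplicities very near the boundary of the moment cone.

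{\bf Note.} Sections 3 and 4 use no representation theory. Section 5 depends only on the statements of Section 1.
\\[1em]
{\small{\bf Contents.} {\bf 1.} Multiplicities \ {\bf 1.1} Definitions \ {\bf 1.2} Approximation theorems \ {\bf 1.3} Configuration varieties \ \ {\bf 2.} Induced varieties \ {\bf 2.1} Construction \ {\bf 2.2} Degree formula \ \ {\bf 3.} Random linear sections \ {\bf 3.1} Definitions \ {\bf 3.2} Heights and lines \ {\bf 3.3} Mixing \ {\bf 3.4} Following the path \ \ {\bf 4.} Degrees \ \ {\bf 5.} Kronecker coefficients \ \ References}

\section{Multiplicities}

\subsection{Definitions}

Let $G=GL(n_1)\times\cdots\times GL(n_b)$ over $\CC$, and let $W$ be a polynomial representation, homogeneous of degree $r_j$ in the $j$th factor. Let $X\subset\PP(W)$ be an irreducible $G$-stable variety of dimension $d\ge1$, with homogeneous coordinate ring $\bigoplus R_k$. For a tuple of partitions $\lam=(\lam^1,\ldots,\lam^b)$, write $\mult_k(\lam)$ for the multiplicity of $V_\lam$ in $R_k^*$.

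Let $\ga$ be the affine space of real tuples with $\sum_i\lam^j_i=r_j$ for each $j$. It carries the Euclidean distance, and the measure $d\lam$ for which integer points have density one. The {\em moment polytope} $\Pi\subset\ga$ is the closure of the set of $\lam/k$ with $\mult_k(\lam)>0$. For $0<\delta\le1$, a point has {\em depth} $\delta$ if $\Pi$ contains the ball of radius $\delta$ about it in $\ga$. We assume that $\Pi$ has such points. Put
$$
\Delta(\lam)=\prod_j\prod_{i<i'}\frac{\lam^j_i-\lam^j_{i'}}{i'-i},
\qquad c=d-\dim\ga-\deg\Delta .
$$
By Okounkov \cite{O} and Kaveh-Khovanskii \cite{KK}, there is a weak limit
$$
k^{-c-\dim\ga}\sum_\lam\mult_k(\lam)\,[\lam/k]\ \longrightarrow\ \mult(\lam)\,d\lam ,
$$
where $[\,\cdot\,]$ is a point mass. Moreover, the {\bf multiplicity density} $\mult(\lam)$ is a constant times the volume of the $c$-dimensional fiber over $\lam$ of a convex body projecting onto $\Pi$. Weyl's dimension formula gives
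\begin{equation}\label{mass}
\int_\Pi\mult(\lam)\Delta(\lam)\,d\lam=\deg X/d!\,.
\end{equation}
We allow $b=0$. Then $\ga$ is a point and $\mult=\deg X/d!$.

A polynomial has {\em size} at most $s$ if it has at most $s$ variables, degree at most $s$, and integer coefficients whose absolute values sum to at most $2^s$. An algorithm receives it as a black box for exact evaluation at points with coordinates in $\mathbf Q(i)$. We write $\poly$ for a quantity bounded by a fixed polynomial in the parameters at hand.

A {\bf presentation} of $X$ of size $s$ is a polynomial of size at most $s$ of the form
$$
\Phi(g,x,u)=\langle\,\ell(u),\ g\cdot F(x)\,\rangle,\qquad g\in G,\ x\in\CC^d,\ u\in\CC^e,
$$
where:
\begin{itemize}
\item $\ell:\CC^e\to W^*$ is a polynomial map whose values span $W^*$;
\item $F:\CC^d\to W$ is a polynomial map which parametrizes $X$ birationally;
\item on $X$, each $x_i$ is a quotient of two forms on $W$ of degree at most $s$.
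\end{itemize}
Only $\Phi$, $s$, the dimensions and the $r_j$ are given to the algorithm. The dimension of $W$ may be exponential in $s$.

\begin{lem}\label{concave}
Suppose $X$ has a presentation of size $s$, and $\lam^0$ has depth $\delta$.\\
(i) If $|\lam-\lam^0|\le r\le\delta/2$, then $\mult(\lam)/\mult(\lam^0)$ and $\Delta(\lam)/\Delta(\lam^0)$ are $e^{O(dr/\delta)}$.\\
(ii) Both $\mult(\lam^0)/\deg X$ and $\Delta(\lam^0)$ are at least $(\delta/2s)^{\poly(s)}$.
\end{lem}
\pf A nonnegative concave function $f$ on $\Pi$ satisfies $f(\lam)\le(1+|\lam-\lam^0|/\delta)f(\lam^0)$ everywhere, and $f(\lam)\ge(1-|\lam-\lam^0|/\delta)f(\lam^0)$ on the ball. Apply this to the linear factors of $\Delta$, and to $\mult^{1/c}$, which is concave by the Brunn-Minkowski inequality. (If $c=0$, then $\mult$ is constant.) This proves (i). The upper bound and (\ref{mass}) give the first part of (ii). Finally, $\lam^j_i-\lam^j_{i+1}\ge\delta$ at $\lam^0$. $\bullet$

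\subsection{Approximation theorems}

To {\em approximate} a positive number means to output, with probability at least $3/4$, a rational number within a factor $1\pm\eps$ of it.

\begin{thm}\label{main}
Given a presentation of $X$ of size $s$ and a rational point $\lam$ of depth $\delta$, one can approximate $\mult(\lam)$ in time polynomial in $s$, $1/\delta$, $1/\eps$ and the bit length of $\lam$.
\end{thm}

Now take $G=GL(n)^3$ and $X=\PP(\CC^n\otimes\CC^n\otimes\CC^n)$, with $n\ge2$. An affine chart gives a presentation of size $\poly(n)$. For a triple $\lam$ of partitions of $k$ with at most $n$ rows, $\mult_k(\lam)$ is the Kronecker coefficient $g(\lam)$.

\begin{thm}\label{kron}
There is a polynomial $p$ with the following property. If $\lam/k$ has depth $\delta$ and $k\ge p(n,1/\delta,1/\eps)$, then
$$
g(\lam)=(1\pm\eps)\,k^c\mult(\lam/k),
$$
and one can approximate $g(\lam)$ in time polynomial in $n$, $\log k$, $1/\delta$ and $1/\eps$.
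\end{thm}

\noindent{\bf Remark.} We will see in Section 5 that this moment polytope contains a ball of radius $n^{-O(1)}$. Shrinking the polytope toward the center of that ball shows that all but a fraction $\eta$ of its volume has depth $\eta\,n^{-O(1)}$. $\bullet$

\subsection{Configuration varieties}

We use the notation of \cite{M}. For $C\subset[n]=\{1,\ldots,n\}$, let $E_C\subset\CC^n$ be the coordinate subspace. For any subset family $D$, the variety $\FF_D$ is the closure of the $GL(n)$-orbit of $z_D=(E_C)_{C\in D}$. Positive integers $\mm=(m_C)$ embed it in $\PP(W)$, where
$$
W=\bigotimes_{C\in D}\big(\textstyle\bigwedge^{|C|}\CC^n\big)^{\otimes m_C}.
$$
Then $R_k$ is spanned by products of minors, with $km_C$ of them on the columns $C$. Its dual is the Schur module $S_{D,k\mm}$.

\begin{cor}
Let $D$ be any subset family. In time polynomial in $n$, $\sum m_C$ and $1/\eps$, one can approximate the leading coefficient of $k\mapsto\dim S_{D,k\mm}$. With a further polynomial dependence on $1/\delta$ and the bit length of $\lam$, one can approximate the multiplicity density of the modules $S_{D,k\mm}$ at any rational $\lam$ of depth $\delta$.
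\end{cor}
\pf We give a presentation, and apply Theorem \ref{main} to the trivial group and to $GL(n)$.

Let $C(j)$ be the intersection of the members of $D$ containing $j$, or $[n]$ if there are none. The stabilizer of $z_D$ consists of the invertible matrices whose $j$th column lies in $E_{C(j)}$ for all $j$. Let $\CC^d$ be the affine space of matrices $x$ which agree with the identity in the positions $(i,j)$ with $i\in C(j)$. At the identity it is complementary to the stabilizer, so $x\mapsto x\cdot z_D$ is dominant.

For general $x$, the $j$th column is the only vector $v\in\bigcap_{C\ni j}xE_C$ with the prescribed entries in $C(j)$. If $p_C$ is the Pl\"ucker vector of $xE_C$, membership in the intersection is given by the linear equations $v\wedge p_C=0$. By Cramer's rule, each entry of $v$ is a quotient of two polynomials in the $p_C$ having the same multidegree, with total degree at most $n$. A common monomial factor turns both into forms of degree $n$ on $W$. Thus we may take
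$$
\Phi(g,x,u)=\prod_{C\in D}\ \prod_{i=1}^{m_C}\det(u_{C,i}\,g\,x_C),
$$
where $x_C$ consists of the columns $C$ of $x$, and $u_{C,i}$ is a $|C|\times n$ matrix. $\bullet$

\section{Induced varieties}

\subsection{Construction}

Let $L$ be a line bundle on an irreducible projective variety $Z$ of dimension $d$, whose function field is $\CC(x_1,\ldots,x_d)$. We say that a polynomial $\Psi(x,u)$ of size at most $s$ {\em presents the pair} $(Z,L)$ if:
\begin{itemize}
\item[(a)] in some rational trivialization of $L$, the functions $\Psi(\cdot,u)$ are regular sections with no common zero;
\item[(b)] each $x_i$ is a quotient of two sections of some $L^j$ with $j\le s$.
\end{itemize}
Sections 3 and 4 prove the following.

\begin{prop}\label{degree}
For such a pair, one can approximate the intersection number $(L^d)$ in time $\poly(s,1/\eps)$.
\end{prop}

We reduce Theorem \ref{main} to this Proposition. The first ingredient is the shifting trick of Guillemin and Sternberg \cite{GS}, and the second is induction along a Grassmannian. We write out the case $G=GL(n)$, with $r=r_1$. For several factors, the same construction is made in each, and the constants multiply.

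Let $\lam^0$ be the given point. By Lemma \ref{concave}(i), after halving $\delta$ we may round $\lam^0$ so that its coordinates have a common denominator $q\le\poly(s,1/\delta,1/\eps)$. Put $t=r+1$ and $\kappa_i=t-\lam^0_{n+1-i}$, so that $\kappa_1>\cdots>\kappa_n>0$. Set $\kappa_{n+1}=0$.

For $a\ge1$, let $\mathrm{St}$ be the space of injections $\iota:\CC^n\to\CC^{n+a}$. Define the {\bf induced variety}
$$
Z=\mathrm{St}\times^G(X\times G/B),
$$
a bundle over $\Gr(n,n+a)$ with fiber $X\times G/B$. It maps to the variety of flags of dimensions $1,\ldots,n$ in $\CC^{n+a}$. Let $L_1,\ldots,L_n$ be the pullbacks of the Pl\"ucker bundles, let $\OO(1)$ be the bundle induced from $X$, and put
$$
L=\OO(q)\otimes\bigotimes_{i=1}^nL_i^{\,q(\kappa_i-\kappa_{i+1})}.
$$

\begin{lem}\label{present}
The pair $(Z,L)$ is presented by an explicit polynomial of size $\poly(s,q,a)$.
\end{lem}
\pf As coordinates take $x$, the entries of a lower unitriangular matrix $y$, and the entries of $z$ in $\iota=\binom Iz$. For $n\times(n+a)$ matrices $h,h'$, put
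$$
\Psi=\Phi(h\iota,x,u)^q\prod_i\,[h'\iota y]_i^{\,q(\kappa_i-\kappa_{i+1})},
$$
where $[\ ]_i$ is the leading $i\times i$ minor.

Since $W$ is polynomial, $(\iota,w)\mapsto\langle\ell(u),(h\iota)w\rangle$ is a regular section of $\OO(1)$. These sections generate $\OO(1)$, because $h\iota$ can be made invertible. The minors generate the $L_i$. At a given point, general parameters make all the factors nonzero. This proves (a).

The entries of $y$ and $z$ are quotients of Pl\"ucker coordinates. Taking $h=(I\ 0)$ shows that $x_i$ is a quotient of sections of some $\OO(j)$ with $j\le s$. The bundles $L\otimes L_i^{-1}$ and $L\otimes\OO(-1)$ have nonzero sections, so (b) follows. $\bullet$

\subsection{Degree formula}

Normalize Lebesgue measure on the Hermitian matrices of a fixed trace by Weyl's formula
$$
\int f(A)\,dA=\int\EE_U f(U\lam U^*)\,\Delta(\lam)^2\,d\lam .
$$
Here $U$ is a Haar unitary matrix, and $\lam$ runs over decreasing diagonal matrices. If $A$ has spectrum $\lam$, put $\phi(A)=\mult(\lam)/\Delta(\lam)$. Let $E$ be a random traceless Hermitian matrix with density proportional to $\det(t+E)^a$ on the set $t+E\ge0$.

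\begin{prop}\label{formula}
With $\nu=n(n+a)-1$, we have
$$
\frac{(L^{\dim Z})}{q^{\dim Z}(\dim Z)!}=\frac{(nt)^\nu}{\nu!}\ \Delta(\lam^0)\ \EE\,\phi(\lam^0+E).
$$
\end{prop}
\pf Let $k$ be a large multiple of $q$. Pushing forward to the Grassmannian and applying the Borel-Weil theorem gives
$$
\dim H^0(Z,L^{k/q})=\sum_\mu\,[R_k^*\otimes V_{k\kappa}:V_\mu]\ \dim V_\mu(\CC^{n+a}),
$$
with $\mu$ running over partitions with at most $n$ rows. By Weyl's formula, the ratio $\dim V_\mu(\CC^{n+a})/\dim V_\mu(\CC^n)$ is a polynomial in $\mu$ with top term $\gamma^{-1}\prod\mu_i^a$, where $\gamma=\prod_{j=0}^{n-1}(a+j)!/j!$.

Weight the constituents of $V_{k\lam}\otimes V_{k\kappa}$ by dimension. By Heckman's theorem \cite{H}, the law of $\mu/k$ tends to that of the spectrum of $U\lam U^*+\kappa$. Since $L$ is nef, the left side of the Proposition is the leading coefficient in $k$, namely
$$
\gamma^{-1}\Delta(\kappa)\int_\Pi\mult(\lam)\Delta(\lam)\,\EE_U\det(U\lam U^*+\kappa)^a\,d\lam .
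$$
The matrix $\kappa$ is conjugate to $t-\lam^0$, and $\Delta(\kappa)=\Delta(\lam^0)$. So this equals
$$
\gamma^{-1}\Delta(\lam^0)\int\phi(A)\det(t+A-\lam^0)^a\,dA .
$$
It remains to normalize the law of $E$. The Laguerre integral of $\Delta(\mu)^2\prod\mu_i^ae^{-\mu_i}$ over $\mu_1>\cdots>\mu_n>0$ equals $\gamma$. By homogeneity, $\int\det(t+E)^a\,dE=\gamma\,(nt)^\nu/\nu!$. $\bullet$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} By Lemma \ref{present} and Propositions \ref{degree} and \ref{formula}, it suffices to find $a\le\poly(s,1/\delta,1/\eps)$ with
$$
\EE\,\phi(\lam^0+E)=(1+O(\eps))\,\phi(\lam^0).
$$
Let $|E|$ be the Frobenius norm. The eigenvalues of $E/t$ lie in $[-1,n-1]$ and sum to zero, so $\det(1+E/t)\le\exp(-|E|^2/2n^2t^2)$. For $|E|\le t/2$, the determinant is at least $\exp(-|E|^2/t^2)$. Hence the density of $E$ is at most
\begin{equation}\label{tail}
(2as)^{\poly(s)}\exp\big(-a|E|^2/\poly(s)\big).
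\end{equation}

The spectrum is a $1$-Lipschitz function of a Hermitian matrix. So Lemma \ref{concave}(i) gives $\phi(\lam^0+E)=(1+O(\eps))\phi(\lam^0)$ when $|E|\le\eps\delta/2d$. By (\ref{mass}) and Lemma \ref{concave}(ii),
$$
\int\phi\,dA\le(2s/\delta)^{\poly(s)}\phi(\lam^0).
$$
Thus (\ref{tail}) provides a polynomial $a$ for which the region $|E|>\eps\delta/2d$ has probability at most $\eps$ and contributes at most $\eps\,\phi(\lam^0)$. $\bullet$

\section{Random linear sections}

\subsection{Definitions}

Let $\Gamma=(1,\Gamma_1,\ldots,\Gamma_M):\CC^m\to\CC^{M+1}$ be a polynomial map, and let $Y\subset\PP^M$ be the closure of its image. Assume that $x_i=P_i(\Gamma)/P_0(\Gamma)$ for forms $P_0,\ldots,P_m$ of a common degree, and that all the $\Gamma_j$ and $P_i$ have size at most $s$. Let $\mu$ be the Fubini-Study volume of $Y$, normalized to mass one and viewed on $\CC^m$.

\begin{prop}\label{sample}
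Given a random point whose law is at most $C\mu$, one can produce a point whose law is within $\eta$ of $\mu$ in total variation, in time $\poly(s,C,1/\eta)$.
\end{prop}

We first describe an ideal process with exact real numbers. Finite precision is treated at the end of Section 3.4.

Let $A$ be an $m\times(M+1)$ matrix with columns numbered from $0$, and put $N=m(M+1)$. Choose a Zariski open set $Y^\circ\subset\CC^m$ which $\Gamma$ identifies with a smooth open subset of $Y$. For $A$ outside some homogeneous hypersurface $\Sigma\subset\CC^N$, the kernel of $A$ meets $Y$ transversally in $\deg Y$ points, all in $Y^\circ$. We include $\{A_{11}=0\}$ in $\Sigma$. Then
$$
I=\{(A,x)\mid A\notin\Sigma,\ x\in Y^\circ,\ A\Gamma(x)=0\}
$$
is an unramified covering of $\CC^N\setminus\Sigma$. The Jacobian $J=\det(A\,d\Gamma(x))$ does not vanish on it.

Let $\pi$ be the pullback to $I$ of the standard Gaussian measure, divided by $\deg Y$. By the coarea formula, the $x$-marginal of $\pi$ is $\mu$. The conditional law of $A$ is the Gaussian on $\{A\Gamma(x)=0\}$, weighted by $|J|^2$. Explicitly, let $T$ be the projection of the image of $d\Gamma$ to $\Gamma^\perp$. Then $A|_T$ is a square Gaussian matrix weighted by $|\det|^2$, and the rest of $A|_{\Gamma^\perp}$ is Gaussian. The weighted matrix is sampled from its QR decomposition, in which the weight raises each diagonal gamma parameter by one. By homogeneity, $|A|$ is independent of $([A],x)$.

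Here is the process. Given $x$, draw $A_1$ from this conditional law. Run a standard complex Brownian motion $A_t$ for $1\le t\le2^R$. Almost surely it avoids $\Sigma$, so it lifts to a path $(A_t,x_t)$ in $I$. Output the last point $x_t$.

If $x$ has law $\mu$, then $(A_t/\sqrt t,\,x_t)$ is a stationary reversible diffusion in the time $\log t$. Its law is $\pi$, and its Dirichlet form is a constant times $\int|\nabla f|^2d\pi$. We call this the {\em stationary case}. If the law of $x$ is at most $C\mu$, every event has at most $C$ times its stationary probability.

Choosing the equations after their solution, and averaging the cost of continuation in this way, are ideas from numerical homotopy methods \cite{BP}, \cite{L}.

\subsection{Heights and lines}

\begin{lem}\label{height}
For a nonzero polynomial $g(x)$ of size $\poly(s)$, we have $\int\big|\log|g|\big|\,d\mu\le\poly(s)$. Also $\int\big|\log|J|\big|\,d\pi\le\poly(s)$.
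\end{lem}
\pf Let $h(Y)$ be the arithmetic self-intersection number of $\OO(1)$, with the Fubini-Study metric, on the closure of $Y$ over $\mathbf Z$. Zhang's inequality \cite[Theorem 5.2]{Z} says that
$$
h(Y)\le(m+1)\,h_0\deg Y
$$
whenever the points of height at most $h_0$ are Zariski dense. The values of $\Gamma$ at roots of unity allow $h_0\le\poly(s)$.

Let $P$ be an integer form which is nonzero on $Y$, and write $\|P\|(y)=|P(y)|/|y|^{\deg P}$. The height of its divisor is
$$
\deg P\cdot h(Y)+\deg Y\int\log\|P\|\,d\mu ,
$$
and effective cycles have nonnegative height \cite[\S3.2]{BGS}. So if $P$ has size $\poly(s)$, then $\int\log\|P\|\,d\mu\ge-\poly(s)$. We also have $\log\|P\|\le\poly(s)$ everywhere. Since $|g|$ is a quotient of two such norms, the first claim follows.

For the second, note that
$$
|J|=|\det A|_T|\cdot|\Gamma\wedge\partial_1\Gamma\wedge\cdots\wedge\partial_m\Gamma|\,/\,|\Gamma| .
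$$
The square of the first factor is a product of $m$ gamma variables. The other two are norms of nonzero vectors of polynomials of size $\poly(s)$. $\bullet$

\medskip
Given $(A,x)\in I$ and a unit vector $V\in\CC^N$, continue the solution $x$ along the line $A+zV$. Let $\varrho(A,x,V)$ be the largest radius of a disc about $z=0$ on which it is holomorphic, with every coordinate omitting the values $0$ and $1$.

\begin{lem}\label{lines}
(i) If $(A,x)$ has law $\pi$ and $V$ is independent and uniform, then $\Pr(\varrho<\rho)\le\poly(s)\,\rho^2$.\\
(ii) Let $g$ be $J$ or some $x_i$, and let $f=\min\big(1,|\log_2|g||/B\big)$. Then
$$
\int(f^2+|\nabla f|^2)\,d\pi\le\poly(s)/B .
$$
\end{lem}
\pf Restrict the covering $I$ to a general line $A+zV$. Complete it to a smooth projective curve $K$, possibly disconnected. On $K$ the function $z$ has degree $\deg Y$. The image of $K$ in $\PP^1\times Y$ consists of components of the zero locus of $m$ sections of $\OO(1,1)$. Hence a hyperplane of $\PP^M$ has degree at most $m\deg Y$ on $K$, and the map $x:K\to\PP^m$ has degree at most $sm\deg Y$. Thus $J$ and the $x_i$ have degree at most $\poly(s)\deg Y$.

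Let $e_p$ be the ramification index of $z$ at a point $p$ where $z$ is finite. Homogenize the $m$ equations to degree $s$ in $x$. Their Jacobians in the affine charts of $\PP^m$ patch to a section on $K$ of the pullback of $\OO(m,ms-m-1)$ from $\PP^1\times\PP^m$. This section is nonzero on each component.

The section vanishes at $p$ to order at least $e_p-1$. Indeed, adjoin the affine coordinates of the branch to the power series ring in $z-z(p)$. This gives an order in the completed local ring of $K$. The Jacobian belongs to the K\"ahler different of the order, which lies in its Dedekind different \cite[\S10]{Ku}, and therefore in the different of the normalization. Consequently $\sum(e_p-1)\le\poly(s)\deg Y$.

Call $p$ {\em special} if $e_p>1$ or some $x_i(p)$ is $0$, $1$ or $\infty$. The sum of $e_p$ over the special points is at most $\poly(s)\deg Y$. In the metric $|dz|$, a point with $\varrho<\rho$ is joined to a special point $p$ by a segment of length less than $\rho$ with no special point in its interior. For each $p$, such points fill an area $O(e_p\rho^2)$. The Gaussian density on a line is bounded, and $\pi$ contains the factor $1/\deg Y$. Integrating over parallel lines proves (i).

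For (ii), Lemma \ref{height} bounds $\int f^2d\pi$. By conformal invariance, the Dirichlet integral of $f$ on $K$ is $O(\deg_K g/B)$. Integrate over parallel lines as before. Averaging over $V$ recovers $1/N$ of the full energy. $\bullet$

\subsection{Mixing}

Let $\omega=dd^c\log|z|^2$ be the Fubini-Study form on $\PP^k$, of volume one. Consider a dominant rational self-map $\Theta$ of $\PP^k$, given by forms of degree $D$. Scale it so that $\|\Theta\|=|\Theta(z)|/|z|^D$ has maximum one. Put $\Omega=\Theta^*\omega$, and let $\bar\pi$ be the probability measure proportional to $\Omega^k$. Write $\square f$ for the trace of $dd^cf$ with respect to $\Omega$, and set
$$
\En(f)=-\int f\,\square f\,d\bar\pi,\qquad\Lambda=-\int\log\|\Theta\|\,d\bar\pi .
$$

\begin{lem}\label{poincare}
Let $0\le f\le1$ be smooth, with compact support in the set where $\Theta$ is defined and unramified. Then
$$
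\Var_{\bar\pi}(f)^2\le\poly(k,D,\Lambda)\,\En(f).
$$
\end{lem}

We compare the Laplacian with an auxiliary Monge-Amp\`ere equation, an idea used by Guo, Phong, Song and Sturm to estimate Green's functions \cite{GPSS}. Here the constant must be polynomial in the dimension.

\medskip
\pf Resolve the indeterminacy of $\Theta$, and fix a K\"ahler form $\omega_1$ on the resolution. For the moment replace $\Omega$ by $\Omega+\tau\omega_1$, with $\tau>0$, in all the definitions. Put $g=f-\int f\,d\bar\pi$. By Yau's theorem \cite{Y}, there is a K\"ahler form $\Omega_\psi=\Omega+dd^c\psi$ with
$$
\Omega_\psi^k=(1+g/2)\,\Omega^k .
$$
The inequality of arithmetic and geometric means gives
$$
\square\psi\ \ge\ k\big((1+g/2)^{1/k}-1\big)\ \ge\ \log(1+g/2)\ \ge\ g/2-g^2/4 .
$$
Multiply by $f$, integrate, and apply Cauchy-Schwarz:
$$
\tfrac14\Var(f)\le\int f\,\square\psi\,d\bar\pi\le\sqrt{\En(f)\En(\psi)} .
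$$
Next, integration by parts gives
$$
\int\psi\,(\Omega^k-\Omega_\psi^k)=\sum_{j=0}^{k-1}\int d\psi\wedge d^c\psi\wedge\Omega^j\wedge\Omega_\psi^{k-1-j},
$$
and every term is nonnegative. Keeping the last one, we get $\En(\psi)\le\frac k2\int|\psi-c_0|\,d\bar\pi$ for any constant $c_0$.

Now normalize $\sup\psi=0$ and let $\tau\to0$. A subsequence of the $\psi$ converges in $L^1(\omega_1^k)$ to an $\Omega$-plurisubharmonic function. The densities of the measures converge uniformly. So it suffices to find, for any $\Omega$-plurisubharmonic $\psi$, a constant $c_0$ with $\int|\psi-c_0|\,d\bar\pi\le\poly(k,D,\Lambda)$.

The function $\psi+\log\|\Theta\|^2$ is bounded above, and so extends to a $D\omega$-plurisubharmonic function on $\PP^k$. Write it as $c_0+Dv$, where $v\le0$ and $v(p)=0$ at some point $p$. On a line through $p$, the Riesz representation shows that $v(z)$ is at least an average over $w$ of $\log|z\wedge w|^2$, with $z,w$ unit vectors. By Jensen's inequality, $e^{-v/2}$ has integral at most $\int_0^1y^{-1/2}dy=2$ on that line. The measure $\omega^k$ is an average of measures on these lines having density at most $k$. Hence
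$$
\int e^{-v/2}\,\omega^k\le2k .
$$
Cauchy's estimate gives $\Omega\le(3D)^2\|\Theta\|^{-2}\omega$. So the relative entropy of $\bar\pi$ with respect to $\omega^k$ is at most $2k(\log3D+\Lambda)$. The entropy inequality now yields
$$
\int(-v/2)\,d\bar\pi\le2k(\log3D+\Lambda)+\log2k .
$$
Since $|\psi-c_0|\le-Dv-2\log\|\Theta\|$, we are done. $\bullet$

\begin{cor}\label{mix}
For some $R\le\poly(s,C,1/\eta)$, the output of the ideal process is within $\eta$ of $\mu$.
\end{cor}
\pf Write $\Gamma=(1,\Gamma')$. Let $A'$ be $A/A_{11}$ with column $0$ removed. The coordinates $(x,A')$ identify $I/\CC^*$ with a Zariski open subset of $\CC^{N-1}$. Its projection to $\PP^{N-1}$ is the polynomial map $\Theta=(-A'\Gamma',\,A')$, and $\pi$ descends to $\bar\pi$. One component of $\Theta$ equals $1$, so Lemma \ref{height} gives
$$
\Lambda\le\poly(s)\Big(1+\int\log(1+|x|^2+|A'|^2)\,d\pi\Big)\le\poly(s).
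$$

Brownian motion on $I/\CC^*$ never leaves this manifold. Its Dirichlet form is, up to a constant, the closure of $\En$ on compactly supported functions. By approximation, Lemma \ref{poincare} holds for all $0\le f\le1$ in the domain of this form. Let $Cf_\tau$ be the density of the motion at time $\tau$. Then
$$
\frac d{d\tau}\Var(f_\tau)\le-\Var(f_\tau)^2/\poly(s),
$$
so $\Var(Cf_\tau)\le C^2\poly(s)/\tau$.

By the skew-product decomposition, $([A_t],x_t)$ is this Brownian motion run with the independent clock $\tau=\int dt/|A_t|^2$, up to a constant. Since $\EE|A_t|^2=Nt$, the Cauchy-Schwarz and Markov inequalities show that the final clock is at least $\eta R/4N$, except with probability $\eta/2$. $\bullet$

\subsection{Following the path}

We now compute the endpoint of the ideal process. By scaling, it suffices to treat $1\le t\le2$ and repeat $R$ times. We may work in the stationary case, provided the failure probability is $O(\eta')$ with $\eta'=\eta/CR$. Below, $\poly$ means $\poly(s,1/\eta')$.

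\medskip
\noindent{\bf A good event.} For a stationary reversible diffusion, the probability that $|f|$ reaches $1$ within unit time is at most a constant times $(\|f\|_2^2+\En(f))^{1/2}$, where $\En$ is now its Dirichlet form \cite{KV}. This applies to the functions of Lemma \ref{lines}(ii). They lie in the form domain, since they are bounded with finite energy and the process is recurrent. So there is $B\le\poly$ such that, except with probability $O(\eta')$,
\begin{equation}\label{good}
|A_t|\le2^B,\qquad|x_{t,i}|\le2^B,\qquad|J(A_t,x_t)|\ge2^{-B}\qquad(1\le t\le2).
\end{equation}
At the same cost in probability, we may assume that $A_t$ moves by at most
$$
\rho_k=\poly\cdot\sqrt{(k+1)2^{-k}}
$$
on every dyadic interval of length $2^{-k}$. We work on this event from now on.

For a point $(A,x)$ of the path, let $\xi(v)=\sum_j\xi_j(v)$ be the germ with $\xi(0)=x$ and $(A+v)\Gamma(\xi(v))=0$, expanded in homogeneous parts. From (\ref{good}) and the inverse function theorem we obtain $B_1\le\poly$ such that:
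\begin{itemize}
\item[(a)] if $|x'-x|\le2^{-B_1}$, then $|A\Gamma(x')|\ge2^{-B_1}|x'-x|$, and Newton's method converges quadratically from $x'$ to $x$;
\item[(b)] on $|v|\le2^{-B_1}$, the germ $\xi$ is holomorphic and $|\xi-x|\le1$.
\end{itemize}

\noindent{\bf One step.} Put $B_2=3B+40$. Consider a dyadic interval of length $2^{-k}$ beginning at $(A,x)$. Call it {\em safe} if every coordinate of $\xi_j$ is at most $2^{B_2}$ on $|v|\le4\rho_k$, for all $j\le j_0$. We choose $j_0$ next.

On a safe interval, the polynomial $P=\sum_{j\le j_0}\xi_j$ has coordinates at most $2^{B_2+1}$ on $|v|\le2\rho_k$. So the residual $(A+v)\Gamma(P(v))$ is at most $2^{B_3}$ there, with $B_3\le\poly$ independent of $j_0$. The residual vanishes to order greater than $j_0$ at the origin. By the Schwarz lemma it is at most $2^{B_3-j_0}$ on $|v|\le\rho_k$.

Take $j_0=B_3+2B_1+1$. The distance $|x_t-P(A_t-A)|$ is continuous and starts at zero. By (a), it is at most $2^{-B_1-1}$ whenever it is at most $2^{-B_1}$. Hence it never exceeds $2^{-B_1-1}$ on the interval. Thus we cross a safe interval by evaluating $P$ once and applying Newton's method.

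We never need all the coefficients of $P$. For a given $v$, the vectors $\xi_j(v)$ are found one at a time by solving the equation as a power series along $A+zv$. Substituting a univariate polynomial into $\Gamma$ requires only interpolation.

\medskip
\noindent{\bf The test.} Draw $k_1$ independent uniform unit vectors $V$. Accept the interval if every coordinate of $(12N\rho_k)^j\xi_j(V)$ is at most $2^{B_2-1}$, for all these $V$ and all $j\le j_0$. Otherwise bisect it, and treat the two halves in order. By (b) and Cauchy's estimate, every interval is accepted at some level $k_0\le\poly$.

Suppose a form $p$ of degree $j$ attains its maximum modulus on the unit sphere at the first basis vector. Subharmonicity in the other variables gives
$$
\EE\log|p(V)|\ge\log\max|p|+j\,\EE\log|V_1|\ge\log\max|p|-\tfrac j2\log3N .
$$
So $|p(V)|\ge(3N)^{-j}\max|p|$ with probability at least $1/2$. An unsafe interval is therefore accepted with probability at most $2^{-k_1}$. With $k_1=k_0+\lceil\log_2(2/\eta')\rceil$, none is accepted, except with probability $\eta'$.

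Conversely, suppose $\varrho(A,x,V)>24N\rho_k$. We use Schottky's theorem in Ahlfors' form \cite{A}: a holomorphic function $f$ omitting $0$ and $1$ on a disc satisfies $\log|f|\le3(7+\log^+|f(0)|)$ on the disc of half the radius. So the coordinates of $\xi(zV)$ are at most $2^{3B+31}$ for $|z|\le12N\rho_k$. By Cauchy's estimate, $V$ causes no rejection.

By Lemma \ref{lines}(i), a given interval of level $k$ is thus rejected, on our event, with probability at most $\poly\cdot\rho_k^2$. There are $2^k$ such intervals. Hence the expected total number of rejections is $\poly$. We stop the algorithm if it exceeds $1/\eta'$ times this bound.

\medskip
\noindent{\bf Precision.} The Brownian path is generated only at the dyadic times that are requested, by sampling midpoints. The tests have slack on both sides, and they affect only the choice of intervals, not the ideal endpoint. By (\ref{good}), the Taylor recursion loses at most $\poly$ bits, and Newton's method restores the precision after each step.

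By Lemma \ref{height} and Markov's inequality, the norms and Gram determinants needed to draw $A_1$ lie within $2^{\pm\poly}$, except with probability $\eta'$. So, outside the failure event, $b$ bits of the ideal output are computed from $b+\poly$ bits of the input and of each random variable used. The time is polynomial. The loss of precision is additive, so we may compose polynomially many runs. Together with Corollary \ref{mix}, this proves Proposition \ref{sample}. $\bullet$

\section{Degrees}

We prove Proposition \ref{degree}. As in \cite{DFK}, the answer will be a product of ratios, each estimated by sampling. The intermediate objects are joins of two linear systems.

\medskip
\noindent{\bf Two linear systems.} Choose random integer vectors $u_0,\ldots,u_d$ with $\poly(s)$ bits, and put $F_j=\Psi(\cdot,u_j)$. With probability at least $0.99$ these sections have no common zero on $Z$. Indeed, the image of $Z$ under the whole system has degree at most $s^d$. So each successive proper intersection has at most $s^d$ components. On each component, the bad values of $u$ lie in a hypersurface of degree at most $s$, and the Schwartz-Zippel lemma applies.

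Put $F=(F_0,\ldots,F_d)$ and $Q=(1,x)$, and let
$$
\omega_L=dd^c\log|F|^2,\qquad\omega_H=dd^c\log|Q|^2 .
$$
On a common resolution these forms represent $L$ and the hyperplane class $H$ of the chart. Let $d_k=(L^kH^{d-k})$. Then $d_0=1$, and we want $d_d$. By conditions (a) and (b) of Section 2.1, the classes $sH-L$ and $s^2L-H$ are effective. Since $L$ and $H$ are nef,
\begin{equation}\label{ratios}
d_k\le s\,d_{k-1},\qquad d_{k-1}\le s^2d_k .
\end{equation}

\noindent{\bf Joins.} Put $S=\lceil10s^3/\eps\rceil$. For $1\le p<S$ and $q=S-p$, define
$$
\Gamma^{(p)}(x,\sigma,\tau)=(Q,\ \tau_2Q,\ldots,\tau_qQ,\ \sigma_1F,\ldots,\sigma_pF).
$$
The $x_i$ and $\tau_j$ are among its components, and $\sigma_j=(\sigma_jF_0)/F_0(x)$. So Section 3 applies, with size $\poly(s,1/\eps)$.

We compute the Fubini-Study measure of this join. Put $\tau_1=1$, and regard $(\sigma|F|,\,\tau|Q|)$ as a point of $\PP^{S-1}$. Let $\theta$ be the fraction of its squared norm carried by the first $p$ coordinates. At a given $x$, rescale $F$ and $Q$ by holomorphic functions so that their norms have zero first derivatives. The K\"ahler form then splits as the form of $\PP^{S-1}$ plus $\theta\omega_L+(1-\theta)\omega_H$. On $\PP^{S-1}$, the variable $\theta$ has the law $\mathrm{Beta}(p,q)$.

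Thus the $x$-marginal is $\nu_p=f_p\,\omega_H^d/Z_p$, where
$$
f_p=\sum_kw_k(p)\,\frac{\omega_L^k\,\omega_H^{d-k}}{\omega_H^d},\qquad
Z_p=\sum_kw_k(p)\,d_k,\qquad
w_k(p)=\binom dk\frac{(p)_k\,(q)_{d-k}}{(S)_d}.
$$
Here $(p)_k$ is the rising factorial. The function $f_p$ is computed from $F$ and its first derivatives.

The conditional law given $x$ is also explicit. Choose $k$ in proportion to the terms of $f_p(x)$, draw $\theta$ from $\mathrm{Beta}(p+k,\,q+d-k)$, and take uniform directions in the two blocks. By Lemma \ref{height}, these computations need only polynomial precision, except with a probability that we may make any inverse polynomial.

\medskip
\noindent{\bf Proof of Proposition \ref{degree}.} The $w_k(p)$ sum to one, and $w_k(1)=w_{d-k}(S-1)\le(d/S)^k$. By (\ref{ratios}),
$$
|Z_1-1|\le\eps/5,\qquad|Z_{S-1}/d_d-1|\le\eps/5,\qquad\omega_H^d\le2\nu_1 .
$$
For $1\le p\le S-2$ we have
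$$
\frac{w_k(p+1)}{w_k(p)}=\frac{p+k}p\cdot\frac{q-1}{q-1+d-k}\ \in\ \Big[\frac1{d+1},\ d+1\Big].
$$
So $f_{p+1}/f_p$ lies in the same interval, and $\nu_p\le(d+1)^2\nu_{p+1}$.

Start with a uniform point of $\PP^d$. For $p=1,2,\ldots$ in turn, lift the current $x$ to the $p$th join by the conditional law, apply Proposition \ref{sample}, and keep only $x$. Errors in total variation add. Hence we can sample each $\nu_p$ to any inverse-polynomial accuracy in polynomial time.

Finally,
$$
Z_{p+1}/Z_p=\int(f_{p+1}/f_p)\,d\nu_p .
$$
By Hoeffding's inequality, polynomially many independent runs estimate all these ratios to relative error $\eps/10S$, with probability at least $0.9$. Their product approximates $d_d$. $\bullet$

\section{Kronecker coefficients}

We prove Theorem \ref{kron}. Here $W=(\CC^n)^{\otimes3}$ and $d=n^3-1$. Fix a point $\xi^0\in\Pi$ of depth $\delta$, and assume that $\eps$ is below a small absolute constant. A {\em triple of size} $k$ is an integer point of $k\ga$. Multiplication by a nonzero highest weight vector is injective in the coordinate ring. This gives the well-known monotonicity (cf. \cite{CHM})
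\begin{equation}\label{mono}
g(\gamma)>0\quad\Longrightarrow\quad g(\lam+\gamma)\ge g(\lam).
\end{equation}
We first compare $g$ with the density on average, and then remove the averaging by (\ref{mono}).

\begin{lem}\label{average}
Let $|\xi-\xi^0|\le\delta/2$ and $0<r\le\eps\delta/4d$. If $k\ge\poly(n,1/r,1/\eps)$, then the mean of $g$ over the triples $\lam$ of size $k$ with $|\lam/k-\xi|\le r$ is $(1+O(\eps))\,k^c\mult(\xi)$.
\end{lem}
\pf Draw a uniform unit vector $w\in W$. Then draw $\lam$ with probability equal to the squared norm of the $\lam$-isotypic part of $w^{\otimes k}$. The resulting law of $\lam$ is
$$
g(\lam)\dim V_\lam\Big/\binom{k+d}d .
$$
Let $\mathrm{sp}(w)\in\ga$ be the triple of spectra of the reduced density matrices of $w$. The estimate of Keyl and Werner \cite{KW}, in the form of \cite{CM}, bounds the conditional probability of a given $\lam^j$ by
$$
(k+1)^{n(n-1)/2}\exp\big(-k\,|\lam^j/k-\mathrm{sp}^j(w)|^2/2\big).
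$$
Therefore
\begin{equation}\label{kw}
\Pr\big(|\lam/k-\mathrm{sp}(w)|>r'\big)\le3(k+1)^{n^2}e^{-kr'^2/6}.
\end{equation}
Letting $k\to\infty$ shows that $\mathrm{sp}(w)$ has density $d!\,\mult\cdot\Delta$.

Take $r'=\eps r/3n$. Up to the error (\ref{kw}), the probability that $|\lam/k-\xi|\le r$ lies between the masses of the balls of radii $r\pm r'$. By Lemma \ref{concave}, both masses are $1+O(\eps)$ times
$$
d!\,\mult(\xi)\,\Delta(\xi)\,\mathrm{vol}(\text{ball of radius }r)\ \ge\ (r/n)^{\poly(n)}.
$$
So the error (\ref{kw}) is negligible for polynomially large $k$. For such $k$, the following also hold within factors $1+O(\eps)$: $\dim V_\lam$ equals $k^{\deg\Delta}\Delta(\xi)$ on the ball, $\binom{k+d}d$ equals $k^d/d!$, and the number of triples in the dilated ball equals its volume. The Lemma follows. $\bullet$

\begin{lem}\label{positive}
If $k\ge\poly(n,1/\delta)$, then every triple $\gamma$ of size $k$ with $|\gamma/k-\xi^0|\le\delta/4$ has $g(\gamma)>0$.
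\end{lem}
\pf Let $\rho=(2n,2n-2,\ldots,2)$ and $\tau=(|\rho|-1,1)$. The rule for tensoring with the standard representation of a symmetric group gives
$$
g(\rho,\rho,\tau)=n-1,\qquad g(\rho\pm\alpha,\rho,\tau)=1
$$
for every simple root $\alpha$. Put $\sigma=(\rho,\rho,\tau)+(\tau,\rho,\rho)$, a triple of size $k_0=2|\rho|$. By (\ref{mono}), $g$ is positive at $\sigma$ and at $\sigma\pm\alpha$, for every simple root of each of the three factors. In particular, $\Pi$ contains a ball of radius $n^{-O(1)}$ about $\sigma/k_0$.

A vector $\beta$ in the root lattice is a sum of at most $3n^2|\beta|$ simple roots and their negatives. So (\ref{mono}) gives
$$
g(j\sigma+\beta)>0\qquad\text{whenever }j\ge3n^2|\beta| .
$$

Take $j=\lfloor\delta k/100k_0\rfloor$ and $k'=k-jk_0$. The point $\xi=(\gamma-j\sigma)/k'$ is within $\delta/2$ of $\xi^0$. Apply Lemma \ref{average} with a small constant $\eps$ and an inverse-polynomial $r\le\delta/(10^3n^2k_0)$. We find a triple $\gamma'$ of size $k'$ with $g(\gamma')>0$, such that $\beta=\gamma-j\sigma-\gamma'$ satisfies $|\beta|\le rk$. Then $3n^2|\beta|\le j$, and $\gamma=\gamma'+(j\sigma+\beta)$. $\bullet$

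\medskip
\noindent{\bf Proof of Theorem \ref{kron}.} Put $\xi^0=\lam/k$, $k'=\lceil\eps k/d\rceil$, and $r=\eps\delta/8d$. Let $\lam^\pm$ be any triples of sizes $k\pm k'$ with
$$
|\lam^\pm/(k\pm k')-\xi^0|\le r .
$$
Then $\lam^+-\lam$ and $\lam-\lam^-$ have size $k'$. After division by $k'$, they lie within $2rk/k'\le\delta/4$ of $\xi^0$. By Lemma \ref{positive} and (\ref{mono}),
$$
g(\lam^-)\le g(\lam)\le g(\lam^+).
$$
Average over $\lam^\pm$ by Lemma \ref{average}. Since $c\le d$, we have $(k\pm k')^c=(1+O(\eps))k^c$, and so
$$
g(\lam)=(1+O(\eps))\,k^c\mult(\lam/k).
$$
Rescale $\eps$, and approximate the right side by Theorem \ref{main}. $\bullet$

\begin{thebibliography}{99}
\small
\bibitem{A} L. Ahlfors, An extension of Schwarz's lemma, Trans. Amer. Math. Soc. 43 (1938).
\bibitem{BP} C. Beltr\'an and L. M. Pardo, Fast linear homotopy to find approximate zeros of polynomial systems, Found. Comput. Math. 11 (2011).
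\bibitem{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, Heights of projective varieties and positive Green forms, J. Amer. Math. Soc. 7 (1994).
\bibitem{BCG} S. Bravyi, A. Chowdhury, D. Gosset, V. Havl\'\i\v cek and G. Zhu, Quantum complexity of the Kronecker coefficients, PRX Quantum 5 (2024).
\bibitem{BFG} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson, Efficient algorithms for tensor scaling, quantum marginals, and moment polytopes, FOCS 2018.
\bibitem{CDKW} M. Christandl, B. Doran, S. Kousidis and M. Walter, Eigenvalue distributions of reduced density matrices, Comm. Math. Phys. 332 (2014).
\bibitem{CDW} M. Christandl, B. Doran and M. Walter, Computing multiplicities of Lie group representations, FOCS 2012.
\bibitem{CHM} M. Christandl, A. Harrow and G. Mitchison, Nonzero Kronecker coefficients and what they tell us about spectra, Comm. Math. Phys. 270 (2007).
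\bibitem{CM} M. Christandl and G. Mitchison, The spectra of quantum states and the Kronecker coefficients of the symmetric group, Comm. Math. Phys. 261 (2006).
\bibitem{DFK} M. Dyer, A. Frieze and R. Kannan, A random polynomial-time algorithm for approximating the volume of convex bodies, J. ACM 38 (1991).
\bibitem{GS} V. Guillemin and S. Sternberg, Geometric quantization and multiplicities of group representations, Invent. Math. 67 (1982).
\bibitem{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, Diameter estimates in K\"ahler geometry, Comm. Pure Appl. Math. 77 (2024).
\bibitem{H} G. Heckman, Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups, Invent. Math. 67 (1982).
\bibitem{HY} R. Hodges and H. Yin, The weight of three flags, arXiv:2612.45309.
\bibitem{IMW} C. Ikenmeyer, K. Mulmuley and M. Walter, On vanishing of Kronecker coefficients, Comput. Complexity 26 (2017).
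\bibitem{KK} K. Kaveh and A. Khovanskii, Convex bodies associated to actions of reductive groups, Mosc. Math. J. 12 (2012).
\bibitem{KW} M. Keyl and R. Werner, Estimating the spectrum of a density operator, Phys. Rev. A 64 (2001).
\bibitem{KV} C. Kipnis and S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986).
\bibitem{Ku} E. Kunz, {\em K\"ahler Differentials}, Vieweg, 1986.
\bibitem{L} P. Lairez, Rigid continuation paths I, J. Amer. Math. Soc. 33 (2020).
\bibitem{Lam} T. Lam, A combinatorial rule for Schubert multiplication, arXiv:2612.22673.
\bibitem{M} P. Magyar, Bott-Samelson varieties and configuration spaces, arXiv preprint, November 1996.
\bibitem{N} H. Narayanan, Estimating certain non-zero Littlewood-Richardson coefficients, arXiv preprint, 2013.
\bibitem{O} A. Okounkov, Brunn-Minkowski inequality for multiplicities, Invent. Math. 125 (1996).
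\bibitem{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).
\bibitem{Z} S. Zhang, Positive line bundles on arithmetic varieties, J. Amer. Math. Soc. 8 (1995).
\end{thebibliography}

\end{document}
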